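# Torsion in the cohomology of $\mathrm{SL}_n(\mathbb Z)$ and its congruence subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of growth, as $n\to\infty$, of the torsion in the cohomology of the principal congruence subgroup of $\mathrm{SL}_n(\mathbb Z)$ of any fixed level $N\ge3$. The torsion subgroup has order $\exp\exp\Theta(n^2\log n)$, and torsion of this size already occurs at a single prime much larger than $n$. At level one, we show that the chain complexes computing Steinberg homology form a free commutative algebra over $\mathbb Z_{(p)}$ in ranks less than $p$. We deduce that, in this range, one torsion class forces exponentially many others.

## 1. Introduction

In this paper, we study how the torsion in the cohomology of arithmetic groups grows with the rank. Let $\Gamma_n(N)$ be the kernel of $\mathrm{SL}_n(\mathbb Z)\to\mathrm{SL}_n(\mathbb Z/N)$. We write $T(\Gamma)$ for the torsion subgroup of $\bigoplus_jH^j(\Gamma;\mathbb Z)$. The *$p$-rank* of a finitely generated abelian group is its number of cyclic summands of $p$-power order.

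Soulé [Sou] used Voronoi's reduction theory to bound the torsion in the cohomology of $\mathrm{SL}_n(\mathbb Z)$, away from small primes, by a doubly exponential function of $n$. This leaves open whether the torsion in this group, or in its congruence subgroups, is really so large. We answer the question for principal congruence subgroups and obtain partial results at level one.

### 1.1. The order of growth at level $N$

For $N\ge3$ the group $\Gamma_n(N)$ is torsion-free, so $T(\Gamma_n(N))$ is finite.

**Theorem 1.1.** *For each $N\ge3$ there is a constant $C$ such that, as $n\to\infty$,*
$$\left(\tfrac14-o(1)\right)n^2\log n\ \le\ \log\log|T(\Gamma_n(N))|\ \le\ Cn^2\log n .$$

The lower bound holds one prime at a time, including at primes that are large compared with both $n$ and $N$.

**Theorem 1.2.** *Fix $N\ge3$. The $\ell$-rank of $T(\Gamma_n(N))$ is at least $n^{(1/4-o(1))n^2}$*

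1. *for each prime $\ell$ dividing $N$, and*
2. *for a sequence of primes $\ell=\ell_n$ with $\ell_n/n\to\infty$.*

We construct the classes by multiplying one torsion class of rank $o(n)$ by the non-torsion classes of complementary rank. A coproduct shows that the products are independent.

### 1.2. An integral freeness theorem at level one

At level one the coproduct of a product has further terms, and we control them with a Hopf algebra structure. Let $\mathrm{St}_n$ be the Steinberg module. Let $C_n$ be the reduced chain complex of the $n$th graded piece of the rank filtration of $BK(\mathbb Z)$, so that
$$H_{n+d}(C_n)\cong H_d(\mathrm{GL}_n(\mathbb Z);\mathrm{St}_n).$$

**Theorem 1.3.** *Let $p$ be a prime. In the derived category of $\mathbb Z_{(p)}$ there are direct summands $Q_n$ of $C_n\otimes\mathbb Z_{(p)}$, for $0<n<p$, such that multiplication gives isomorphisms*
$$\mathrm{Sym}\Big(\bigoplus_jQ_j\Big)_n\ \xrightarrow{\ \sim\ }\ C_n\otimes\mathbb Z_{(p)}\qquad\text{for all }n<p .$$

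Define integers $\beta_j$ by
$$\sum_{j\ge0}\beta_jx^j=\frac{1+x}{1-x^3-x^5-x^7-\cdots}.$$
Then $\beta_3=\beta_4=\beta_5=1$ and $\beta_j=\beta_{j-2}+\beta_{j-3}$ for $j\ge4$. So $\beta_j$ is nondecreasing for $j\ge3$ and grows like $\rho^j$, where $\rho=1.3247\ldots$ satisfies $\rho^3=\rho+1$.

**Theorem 1.4.** *Suppose that $m$ is odd and $H^*(\mathrm{SL}_m(\mathbb Z);\mathbb Z)$ has $p$-torsion. Then $T(\mathrm{SL}_n(\mathbb Z))$ has $p$-rank at least $\beta_{n-m}$ whenever $m+3\le n\le p-2$.*

In this range $\mathrm{SL}_n(\mathbb Z)$ has no element of order $p$.

**Corollary 1.5.** *Let $k$ be even, and let $p$ divide the numerator of $B_k/k$, where $B_k$ is the Bernoulli number. Then $T(\mathrm{SL}_n(\mathbb Z))$ has $p$-rank at least $\beta_{n-4k+1}$ whenever $4k+2\le n\le p-2$.*

For example, the $691$-rank is at least $\beta_{n-47}$ for $50\le n\le689$. For Steinberg homology there is also a statement valid for every prime, with no upper limit on the rank.

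**Theorem 1.6.** *For every prime $p$, the $p$-rank of $\bigoplus_{n+d\le j}H_d(\mathrm{GL}_n(\mathbb Z);\mathrm{St}_n)$ is at least $\rho^{\,j/2-o(j)}$.*

Thus the torsion on the first page of Quillen's rank spectral sequence, in total degrees at most $j$, has order at least doubly exponential in $j$.

### 1.3. Relation to earlier work

Most work on torsion growth, such as [BV], fixes the ambient group and varies the level. When the rank varies, the upper bounds go back to [Sou], and the torsion in the stable range is described by $K$-theory [Cha, Cal]. We know of no earlier lower bound of the size given by Theorem 1.1.

The Hopf algebra structure on rational Steinberg homology is due to Brown, Chan, Galatius and Payne [BCGP] and to Ash, Miller and Patzt [AMP]. We need the space-level construction of [BCGP], because it applies to integral chains. Theorem 1.3 is an integral form of Leray's structure theorem, proved with the Eulerian idempotent; see [Pat].

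Proposition 3.1 is an integral version of the argument with generalized modular symbols of Ash and Borel [AB]. The estimate for Betti numbers follows the method of Rohlfs [Roh, Kio]. The upper bound combines Gabber's lemma, as used in [Sou], with the volume count of van Woerden [vW].

### 1.4. What remains open

We do not determine the constant in Theorem 1.1. At level one our results fall short in two ways. The lower bound for the $p$-rank is exponential in $n$, rather than in $n^2\log n$. Moreover, we do not prove that primes $p>n+1$ occur in $T(\mathrm{SL}_n(\mathbb Z))$ for all large $n$. By Corollary 1.5 this would follow if, for all large $n$, the numerator of some $B_k/k$ with $k\le n/5$ had a prime factor exceeding $n+1$.

## 2. Preliminaries

### 2.1. Steinberg modules and duality

Let $V$ be a $\mathbb Q$-vector space of dimension $n$. The Steinberg module $\mathrm{St}(V)$ is the top reduced homology group of the Tits building of $V$. It is a subgroup of the free abelian group on complete flags. It is generated by the apartment classes
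$$[v_1,\dots,v_n]=\sum_{\sigma\in S_n}\mathrm{sgn}(\sigma)\,\big(\langle v_{\sigma(1)}\rangle\subset\langle v_{\sigma(1)},v_{\sigma(2)}\rangle\subset\cdots\big),$$
where $v_1,\dots,v_n$ is a basis.

Let $\Gamma\subset\mathrm{GL}_n(\mathbb Z)$ have finite index, and let $\Lambda\subset\mathbb Q$ be a ring in which the orders of its finite subgroups are invertible. Borel–Serre duality [BS, PS] gives
$$H_d(\Gamma;\mathrm{St}_n\otimes\Lambda)\cong H^{\binom n2-d}(\Gamma;\Lambda\otimes{\det}^{n-1}).\tag{1}$$

### 2.2. The rank filtration

Let $F_n$ be the rank filtration on the Waldhausen model of $BK(\mathbb Z)$, and put $C_n=C_*(F_n,F_{n-1};\mathbb Z)$. Then $C_0\simeq\mathbb Z$. Quillen [Q2] identified $H_*(C_n)$ with Steinberg homology, as in §1.2, and showed that it is finitely generated in each degree.

We use the following from [BCGP, §3]. Direct sum and edgewise subdivision define filtered maps
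$$BK(\mathbb Z)\times BK(\mathbb Z)\to BK(\mathbb Z),\qquad BK(\mathbb Z)\to BK(\mathbb Z)\times BK(\mathbb Z),$$
which satisfy the axioms of a commutative bialgebra up to filtered homotopy. Pass to associated graded spaces and apply the Eilenberg–Zilber theorem. This makes $C=\bigoplus_n C_n$ a connected commutative bialgebra, graded by rank, in the derived category of $\mathbb Z$. We denote its product, coproduct, unit and counit by $\mu,\Delta,\eta,\epsilon$.

We also need the lower bound
$$\dim H_{2n}(C_n;\mathbb Q)+\dim H_{2n-1}(C_n;\mathbb Q)\ge\beta_n.\tag{2}$$
Indeed, by [PW, Theorem B], $H_*(C;\mathbb C)$ surjects onto $\Lambda(t)\otimes T(s_3,s_5,\dots)$. Here $t$ has rank and degree $1$, and $s_i$ has rank $i$ and degree $2i$. See also [BPP]. The version with generators $s_3,\dots,s_{23}$ was proved earlier in [BCGP].

### 2.3. Stable homology

There is an absolute integer constant $c$ such that the following hold for $m\ge c(i+1)$.

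* For $R=\mathbb Z$ or $\mathbb Z/N$, the map $H_i(\mathrm{SL}_m(R))\to H_i(\mathrm{SL}(R))$ is an isomorphism [vdK].
* The group $\mathrm{SL}_m(\mathbb Z/N)$ acts trivially on $H_i(\Gamma_m(N);\mathbb Q)$ [Bor].

For $\mathrm{GL}_m(\mathbb Z)$, the group $H_i$ is stable as soon as $m\ge2i+3$ [vdK].

For even $k\ge2$ we use three computations [Q1], [Wei, VI.10.1].

* $K_{2k-1}(\mathbb F_q)\cong\mathbb Z/(q^k-1)$.
* $K_{2k-1}(\mathbb Z)$ is finite, and each prime $\ell$ dividing its order satisfies $(\ell-1)\mid k$.
* $K_{2k-2}(\mathbb Z)$ is finite, and its order is divisible by the numerator of $B_k/k$.

**Lemma 2.1.** *Let $Y$ be a connected infinite loop space and $\ell$ a prime. The Hurewicz map $\pi_i(Y)_{(\ell)}\to H_i(Y;\mathbb Z_{(\ell)})$ is injective for $0<i\le2\ell-3$.*

*Proof.* The infinite loop structure gives a retraction of $\pi_i(Y)\to\pi_i^s(Y)$. The first $\ell$-torsion in the stable stems has degree $2\ell-3$, and $Y$ is connected. So the Atiyah–Hirzebruch spectral sequence gives $\pi_i^s(Y)_{(\ell)}\cong H_i(Y;\mathbb Z_{(\ell)})$ in the stated range. ∎

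## 3. Products and coproducts at level $N$

Fix $N\ge3$ and write $\Gamma_n=\Gamma_n(N)$. Let $b(\Gamma)$ denote the sum of the rational Betti numbers of $\Gamma$.

**Proposition 3.1.** *Let $n=r+s$ with $r,s\ge1$. Then $T(\Gamma_n)$ contains the direct sum of $b(\Gamma_s)$ copies of $T(\Gamma_r)$.*

*Proof.* Write $V=\mathbb Q^n=A\oplus B$, where $A$ and $B$ are the coordinate subspaces of dimensions $r$ and $s$. Put $L=\Gamma_r\times\Gamma_s$. The stabilizer $P$ of $A$ in $\Gamma_n$ contains $L$, and taking diagonal blocks is a retraction $P\to L$.

Send a pair of complete flags $A_\bullet,B_\bullet$ to the signed sum of all complete flags made of subspaces $A_i\oplus B_j$, with the sign of the corresponding shuffle. This defines the $L$-equivariant product of [MNP],
$$\mu\colon\mathrm{St}(A)\otimes\mathrm{St}(B)\to\mathrm{St}(V),$$
which concatenates apartment classes.

For a subspace $W$ of dimension $r$, keep only the flags through $W$, and split each into a flag in $W$ and a flag in $V/W$. This defines
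$$\delta_W\colon\mathrm{St}(V)\to\mathrm{St}(W)\otimes\mathrm{St}(V/W).$$
The class $\delta_W[v_1,\dots,v_n]$ vanishes unless $W$ is spanned by some of the $v_i$. Under $B\cong V/A$, the composite $\delta_A\mu$ is the identity. Summing over the orbit of $A$ gives a $\Gamma_n$-equivariant map
$$\delta\colon\mathrm{St}(V)\to\bigoplus_{W\in\Gamma_n\cdot A}\mathrm{St}(W)\otimes\mathrm{St}(V/W)=\mathrm{Ind}_P^{\Gamma_n}\big(\mathrm{St}(A)\otimes\mathrm{St}(V/A)\big).$$

We claim that $\delta\mu$ takes values in the summand $W=A$. Suppose that $W\in\Gamma_n\cdot A$ and $\delta_W\mu\ne0$. Then $W=(W\cap A)\oplus(W\cap B)$. Moreover, $W\cap\mathbb Z^n$ and $A\cap\mathbb Z^n$ have the same reduction modulo $N$. A primitive vector of $B\cap\mathbb Z^n$ is not congruent to a vector of $A\cap\mathbb Z^n$. Hence $W\cap B=0$ and $W=A$, as claimed.

By Shapiro's lemma and the claim, the composite
$$H_*(L;\mathrm{St}_r\otimes\mathrm{St}_s)\xrightarrow{\mu}H_*(\Gamma_n;\mathrm{St}_n)\xrightarrow{\delta}H_*(P;\mathrm{St}_r\otimes\mathrm{St}_s)\to H_*(L;\mathrm{St}_r\otimes\mathrm{St}_s)$$
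is the identity. Steinberg modules are free abelian, so the Künneth theorem embeds $H_*(\Gamma_r;\mathrm{St}_r)\otimes H_*(\Gamma_s;\mathrm{St}_s)$ in the first group. Now apply (1) with $\Lambda=\mathbb Z$. ∎

## 4. Proof of Theorems 1.1 and 1.2

To apply Proposition 3.1 we need many rational classes and one torsion class.

### 4.1. Betti numbers

The following estimate is known [Roh, Kio], and we recall its proof.

**Lemma 4.1.** *If $s=2g$, then*
$$b(\Gamma_s)\ge\prod_{i=1}^g|\zeta(1-2i)|=\exp\big(\tfrac14s^2\log s+O(s^2)\big).$$

*Proof.* Let $J$ be the standard symplectic matrix, and let $\tau(h)=Jh^{-T}J^{-1}$. This involution preserves $\Gamma_s$ and acts isometrically on $X=\mathrm{SL}_s(\mathbb R)/\mathrm{SO}(s)$. Its Lefschetz number on $\Gamma_s\backslash X$ is the Euler characteristic of its fixed set [Roh].

Since $\Gamma_s$ acts freely on $X$, each component of the fixed set has the form $Z\backslash X^{\gamma\tau}$. Here $\gamma\in\Gamma_s$ satisfies $\gamma\tau(\gamma)=1$, and $Z$ is the centralizer of $\gamma\tau$ in $\Gamma_s$. The set $X^{\gamma\tau}$ is convex, hence contractible.

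The condition on $\gamma$ says that the unimodular matrix $\gamma J$ is alternating, and $Z$ is the level $N$ subgroup of its symplectic group. All unimodular alternating forms of rank $2g$ are isomorphic. By Harder's formula [Har], every component therefore has Euler characteristic
$$|\mathrm{Sp}_{2g}(\mathbb Z/N)|\prod_{i=1}^g\zeta(1-2i).$$
There is at least one component, and $b(\Gamma_s)$ is at least the absolute value of the Lefschetz number. The asymptotic formula follows from $|\zeta(1-2i)|=2(2i-1)!\,\zeta(2i)/(2\pi)^{2i}$. ∎

### 4.2. A first torsion class

**Lemma 4.2.** *If $\ell$ is a prime dividing $N$ and $m\ge3$, then $T(\Gamma_m)$ has $\ell$-torsion.*

*Proof.* The group $H_1(\Gamma_m)$ is finite by property (T). It surjects onto $\Gamma_m(N)/\Gamma_m(N\ell)\cong\mathfrak{sl}_m(\mathbb F_\ell)$. So $H^2(\Gamma_m;\mathbb Z)$ has $\ell$-torsion. ∎

For other primes we compare with relative $K$-theory, following an idea of Charney [Cha].

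**Lemma 4.3.** *Let $q$ be a prime dividing $N$, let $k\ge2$ be even, and let $\ell>\max(N,k+1)$ be a prime dividing $q^k-1$. Then $T(\Gamma_m)$ has $\ell$-torsion for all $m\ge c(2k+2)$.*

*Proof.* Take all homology with coefficients in $\mathbb Z_{(\ell)}$, and put $j=2k-2$. Let $F$ be the homotopy fiber of
$$B\mathrm{SL}(\mathbb Z)^+\to B\mathrm{SL}(\mathbb Z/N)^+.\tag{3}$$
Both spaces are simply connected, and $F$ is a connected infinite loop space.

The kernel of $\mathrm{SL}(\mathbb Z/N)\to\prod_{q'\mid N}\mathrm{SL}(\mathbb F_{q'})$ is a union of finite groups of order prime to $\ell$. Hence $K_{2k-1}(\mathbb Z/N)_{(\ell)}$ is the sum of the groups $K_{2k-1}(\mathbb F_{q'})_{(\ell)}$, which is finite and nonzero. On the other hand, $K_{2k-1}(\mathbb Z)_{(\ell)}=0$. So $\pi_j(F)$ has $\ell$-torsion, and by Lemma 2.1 so does $H_j(F)$.

Suppose, for a contradiction, that $H_i(\Gamma_m)$ is torsion-free for all $i\le j$. By §2.3, the perfect group $G=\mathrm{SL}_m(\mathbb Z/N)$ then acts trivially on these homology groups.

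Let $E\to BG$ be the pullback of the fibration (3). Its local systems $H_*(F)$ are constant. The maps $BG\to B\mathrm{SL}(\mathbb Z/N)^+$ and $B\mathrm{SL}_m(\mathbb Z)\to B\mathrm{SL}(\mathbb Z)^+$ are homology isomorphisms in degrees at most $j+3$. It follows that $H_i(E,B\mathrm{SL}_m(\mathbb Z))=0$ for $i\le j+1$.

The map $B\mathrm{SL}_m(\mathbb Z)\to E$ lies over $BG$, so there is a Serre spectral sequence
$$H_u(G;M_t)\Rightarrow H_{u+t}(E,B\mathrm{SL}_m(\mathbb Z)),\qquad M_t=H_t(F,B\Gamma_m).$$
For $t\le j+1$, the module $M_t$ is an extension of a submodule of $H_{t-1}(\Gamma_m)$ by a quotient of $H_t(F)$. Both have trivial action. So $G$ acts on $M_t$ through an abelian group, and hence trivially.

If $t\le j+1$ were minimal with $M_t\ne0$, we would have
$$M_t=H_0(G;M_t)=H_t(E,B\mathrm{SL}_m(\mathbb Z))=0.$$
Thus $M_t=0$ for all $t\le j+1$, and $H_j(\Gamma_m)\cong H_j(F)$. This group has torsion, a contradiction. The lemma follows by universal coefficients. ∎

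*Proof of Theorem 1.2.* For (1), choose $r\in\{3,4\}$ with $n-r$ even. Then combine Proposition 3.1 with Lemmas 4.1 and 4.2.

For (2), fix a prime $q\mid N$. Let $k=2\lfloor n/\log n\rfloor$, and let $\ell_n$ be the largest prime factor of $q^k-1$. By Stewart's theorem [Ste],
$$\ell_n>k\exp\big(\log k/(104\log\log k)\big)$$
for large $k$. Hence $\ell_n/n\to\infty$, and Lemma 4.3 applies for large $n$. Choose $r\in\{c(2k+2),\,c(2k+2)+1\}$ with $n-r$ even. Then $r=o(n)$. By Proposition 3.1 and Lemma 4.1, the $\ell_n$-rank of $T(\Gamma_n)$ is at least
$$b(\Gamma_{n-r})\ge n^{(1/4-o(1))n^2}.\qquad∎$$

### 4.3. The upper bound

*Proof of Theorem 1.1.* The lower bound follows from Theorem 1.2. For the upper bound we construct a small chain complex.

Let $D=\binom{n+1}2$, and let $\mathcal P\subset\mathbb R^D$ be the cone of positive definite symmetric matrices. Voronoi's decomposition covers $\mathcal P$ by a $\mathrm{GL}_n(\mathbb Z)$-invariant fan, locally finite on $\mathcal P$. Each of its cones is spanned by the matrices $vv^T$, where $v$ runs over the minimal vectors of some positive definite form.

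Two distinct minimal vectors of a form are not congruent modulo $N$, since their difference has at most twice the minimal length. So the rays of each cone have distinct images in $(\mathbb Z/N)^n/\pm1$. Fix a total order on this finite set, and give each cone the corresponding pulling triangulation. These triangulations add no rays, agree on faces, and are $\Gamma_n$-invariant.

The group $\Gamma_n$ acts freely on the simplicial cones that meet $\mathcal P$. Their orbits form a basis of a chain complex computing the Borel–Moore homology of $\Gamma_n\backslash\mathcal P$. By Poincaré duality, this homology is $H^{D-*}(\Gamma_n;\mathbb Z)$.

We now count the orbits. Normalize a form to have minimum $1$. By Banaszczyk's transference theorem [Ban], the dual lattice contains $n$ independent vectors of length at most $n$, and so has a basis of vectors of length at most $n^2$. In the corresponding coordinates, every minimal vector has entries of absolute value at most $n^2$. Thus each $\mathrm{GL}_n(\mathbb Z)$-orbit of maximal Voronoi cones has a representative whose generators $vv^T$ lie in $[-n^4,n^4]^D$.

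Any $D$ independent generators span, together with the origin, a simplex of volume at least $1/D!$ inside this cube. Cones with disjoint interiors give simplices with disjoint interiors. Put $M=D!\,(2n^4)^D$. Then there are at most $M$ orbits of maximal Voronoi cones, and each such cone is triangulated into at most $M$ maximal simplicial cones. Since $[\mathrm{GL}_n(\mathbb Z):\Gamma_n]\le N^{n^2}$, our chain complex has total rank at most
$$S=N^{n^2}M^2\,2^D=\exp O(n^2\log n).$$

The torsion in each homology group is the torsion in the cokernel of a boundary matrix. Its order divides every nonzero minor of maximal size. Each column of a boundary matrix has Euclidean norm at most $D$, so Hadamard's inequality gives $|T(\Gamma_n)|\le D^S$. ∎

## 5. Freeness over $\mathbb Z_{(p)}$

*Proof of Theorem 1.3.* We work in the derived category of $\mathbb Z_{(p)}$, in which idempotents split. We write $C$ for $C\otimes\mathbb Z_{(p)}$ and discard all terms of rank at least $p$. For $k<p$, the object $\mathrm{Sym}^k$ is the image of the symmetrizing idempotent on a $k$th tensor power. Higher symmetric powers of objects of positive rank vanish in our range.

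Let $*$ denote convolution, and put $I=\mathrm{id}-\eta\epsilon$. Since $I^{*k}$ vanishes in ranks less than $k$, we may define
$$\pi=\log^*(\mathrm{id})=\sum_{k=1}^{p-1}\frac{(-1)^{k-1}}k\,I^{*k}.$$

In the convolution algebra of maps $C\otimes C\to C$, consider $i_1=\mathrm{id}\otimes\epsilon$ and $i_2=\epsilon\otimes\mathrm{id}$. Commutativity of the product gives $i_1*i_2=\mu=i_2*i_1$. Therefore $\log^*\mu=\log^*i_1+\log^*i_2$. The maps $\mu,i_1,i_2$ are coalgebra maps, so precomposition with each respects convolution. This gives
$$\pi\mu=\pi\otimes\epsilon+\epsilon\otimes\pi.\tag{4}$$

By (4), $\pi$ annihilates products of two factors of positive rank. Each $I^{*k}$ with $k\ge2$ factors through such a product. Hence $\pi\pi=\pi I=\pi$. Let $Q=\bigoplus_{n>0}Q_n$ be the image of $\pi$, and let $\phi\colon\mathrm{Sym}(Q)\to C$ be given by multiplication.

In each rank, both sides are bounded below and have finitely generated homology groups. It therefore suffices to show that $\phi$ is an isomorphism on homology with coefficients in $\mathbb F_p$. Write $H=H_*(C;\mathbb F_p)$ and $U=\pi H$. By the Künneth theorem, the map in question is $\mathrm{Sym}(U)\to H$.

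The map $I-\pi$ takes values in decomposable elements. By induction on rank, $U$ generates $H$, which proves surjectivity.

For injectivity, let $\Delta^{(k)}\colon H\to H^{\otimes k}$ be the iterated coproduct, and put $\psi_k=\pi^{\otimes k}\Delta^{(k)}$. Take homogeneous $x_1,\dots,x_l\in U$, and expand
$$\Delta^{(k)}(x_1\cdots x_l)=\Delta^{(k)}(x_1)\cdots\Delta^{(k)}(x_l).$$
By (4), a term survives $\pi^{\otimes k}$ only if each of the $k$ slots receives a factor of positive rank from exactly one $x_i$. Each $x_i$ supplies such a factor to at least one slot. It follows that $\psi_k(x_1\cdots x_l)=0$ for $l>k$. For $l=k$, it is the sum of all permutations of $x_1\otimes\cdots\otimes x_k$, with Koszul signs.

Suppose that $\sum_ky_k$ is a nonzero element of the kernel, with $y_k\in\mathrm{Sym}^k(U)$. Let $k\ge1$ be minimal with $y_k\neq0$. Applying $\psi_k$ gives $k!\,y_k=0$. This is impossible, since $k<p$. ∎

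## 6. Proof of Theorems 1.4 and 1.6 and Corollary 1.5

### 6.1. Large primes

*Proof of Theorem 1.4.* Work over $\mathbb Z_{(p)}$. Since $p>n+1$, the duality (1) applies to $\mathrm{GL}_j(\mathbb Z)$ for all $j\le n$. It identifies $H_*(C_j)$ with a direct summand of $H^*(\mathrm{SL}_j(\mathbb Z);\mathbb Z_{(p)})$. For odd $j$ this summand is everything, because $\mathrm{GL}_j(\mathbb Z)=\mathrm{SL}_j(\mathbb Z)\times\{\pm1\}$. In particular, $H_*(C_m)$ has torsion.

Every object of the derived category of $\mathbb Z_{(p)}$ is the sum of its shifted homology groups. If $Q_1,\dots,Q_m$ all had torsion-free homology, then so would $C_m$, by Theorem 1.3. Hence some $Q_{m'}$ with $m'\le m$ has a summand $M$ that is a shift of a nonzero finite cyclic group.

Write $Q=M\oplus Q'$. By Theorem 1.3, the derived tensor product
$$M\otimes\mathrm{Sym}(Q')_{n-m'}$$
is a direct summand of $C_n$. Since $M\otimes\mathbb Q=0$, the second factor has the same rational homology as $C_{n-m'}$. By (2), it has as a summand the sum of $\beta_{n-m'}$ shifted copies of $\mathbb Z_{(p)}$. So $H_*(C_n)$ has $p$-rank at least $\beta_{n-m'}\ge\beta_{n-m}$. ∎

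*Proof of Corollary 1.5.* The group $K_{2k-2}(\mathbb Z)$ has $p$-torsion, and $2k-2\le2p-3$. By Lemma 2.1 and stability, $H_{2k-2}(\mathrm{GL}_m(\mathbb Z);\mathbb Z)$ has $p$-torsion for $m=4k-1$. Since $m$ and $p$ are odd, so does $H^{2k-1}(\mathrm{SL}_m(\mathbb Z);\mathbb Z)$. Now apply Theorem 1.4. ∎

### 6.2. Arbitrary primes

*Proof of Theorem 1.6.* We first find one $p$-torsion class in $H_*(C)$. For $p=2$, use $H_1(\mathrm{GL}_1(\mathbb Z);\mathbb Z)=\mathbb Z/2$.

For odd $p$, the group $\mathrm{GL}_p(\mathbb Z)$ contains $\mathbb Z/p$. It does not contain $(\mathbb Z/p)^2$, whose faithful rational representations have dimension at least $2(p-1)$. So the $p$-primary part of its Farrell cohomology is nonzero and periodic [Bro, X.6]. For $i<-1$ we have
$$\widehat H^i(\mathrm{GL}_p(\mathbb Z);\mathbb Z)\cong H_{\binom p2-1-i}(\mathrm{GL}_p(\mathbb Z);\mathrm{St}_p)$$
by [Bro, X.3]. Hence $H_*(C_p)$ has $p$-torsion.

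Grade $H=H_*(C;\mathbb F_p)$ by total degree. It is a connected graded-commutative Hopf algebra, finite-dimensional in each degree. Let $x\in H_e$ be the reduction of a generator of a nonzero cyclic $p$-primary summand of $H_e(C)$. Then $x\ne0$.

The subalgebra $K$ generated by $H_{\le e}$ is a finitely generated Hopf subalgebra. So $\dim K_{\le j}$ is bounded by a polynomial in $j$. By [MM, Theorem 4.4], $H$ is a free $K$-module. Let $B\subset H$ be the span of a homogeneous $K$-basis. Then multiplication by $x$ is injective on $B$, and (2) gives
$$\dim B_{\le j}\ \ge\ \frac{\dim H_{\le j}}{\dim K_{\le j}}\ \ge\ \rho^{\,j/2-o(j)}.$$

Let $t_i$ be the $p$-rank of $H_i(C)$. The reductions of integral classes form a subspace of $H_i$ of codimension $t_{i-1}$. Multiplication by $x$ maps this subspace into the reductions of $p$-primary torsion classes of degree $i+e$, which form a space of dimension $t_{i+e}$. Therefore
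$$\dim B_i\le t_{i-1}+t_{i+e}.$$
Summing over $i\le j-e$ gives $2\sum_{i\le j}t_i\ge\dim B_{\le j-e}$, and the theorem follows. ∎

## References

[AB] A. Ash and A. Borel, *Generalized modular symbols*, in Lecture Notes in Math. 1447, Springer, 1990.

[AMP] A. Ash, J. Miller and P. Patzt, *Hopf algebras, Steinberg modules, and the unstable cohomology of $\mathrm{SL}_n\mathbb Z$ and $\mathrm{GL}_n\mathbb Z$*, preprint, 2024.

[Ban] W. Banaszczyk, *New bounds in some transference theorems in the geometry of numbers*, Math. Ann. 296 (1993).

[BV] N. Bergeron and A. Venkatesh, *The asymptotic growth of torsion homology for arithmetic groups*, J. Inst. Math. Jussieu 12 (2013).

[Bor] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. École Norm. Sup. 7 (1974).

[BS] A. Borel and J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).

[BCGP] F. Brown, M. Chan, S. Galatius and S. Payne, *Hopf algebras in the cohomology of $\mathcal A_g$, $\mathrm{GL}_n(\mathbb Z)$, and $\mathrm{SL}_n(\mathbb Z)$*, arXiv:2405.11528.

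[BPP] F. Brown, E. Panzer and J.-L. Portner, *The motivic Lie algebra embeds into the cohomology of the general linear group*, arXiv:2607.29671.

[Bro] K. S. Brown, *Cohomology of groups*, Springer, 1982.

[Cal] F. Calegari, *The stable homology of congruence subgroups*, Geom. Topol. 19 (2015).

[Cha] R. Charney, *On the problem of homology stability for congruence subgroups*, Comm. Algebra 12 (1984).

[Har] G. Harder, *A Gauss–Bonnet formula for discrete arithmetically defined groups*, Ann. Sci. École Norm. Sup. 4 (1971).

[Kio] S. Kionke, *Lefschetz numbers of symplectic involutions on arithmetic groups*, Pacific J. Math. 271 (2014).

[MNP] J. Miller, R. Nagpal and P. Patzt, *Stability in the high-dimensional cohomology of congruence subgroups*, Compos. Math. 156 (2020).

[MM] J. Milnor and J. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).

[Pat] F. Patras, *L'algèbre des descentes d'une bigèbre graduée*, J. Algebra 170 (1994).

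[PW] P. Patzt and T. Willwacher, *The graph complex and the homology of the general linear groups revisited*, arXiv:2610.12263.

[PS] A. Putman and D. Studenmund, *The dualizing module and top-dimensional cohomology group of $\mathrm{GL}_n(\mathcal O)$*, Math. Z. 300 (2022).

[Q1] D. Quillen, *On the cohomology and $K$-theory of the general linear groups over a finite field*, Ann. of Math. 96 (1972).

[Q2] D. Quillen, *Finite generation of the groups $K_i$ of rings of algebraic integers*, in Lecture Notes in Math. 341, Springer, 1973.

[Roh] J. Rohlfs, *The Lefschetz number of an involution on the space of classes of positive definite quadratic forms*, Comment. Math. Helv. 56 (1981).

[Sou] C. Soulé, *Perfect forms and the Vandiver conjecture*, J. Reine Angew. Math. 517 (1999).

[Ste] C. L. Stewart, *On divisors of Lucas and Lehmer numbers*, Acta Math. 211 (2013).

[vdK] W. van der Kallen, *Homology stability for linear groups*, Invent. Math. 60 (1980).

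[vW] W. van Woerden, *An upper bound on the number of perfect quadratic forms*, Adv. Math. 365 (2020).

[Wei] C. Weibel, *The $K$-book*, American Mathematical Society, 2013.
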